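\documentclass[10pt]{article}
\usepackage[in]{fullpage}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[mathscr]{euscript}
\usepackage[parfill]{parskip}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}
\newcommand{\M}{\mathscr{M}}
\newcommand{\Mb}{\overline{\mathscr{M}}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Stw}{\mathsf{S}_{12}}

\begin{document}
\title{Betti numbers of $\Mb_{g,n}$ in large genus}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
Let $\Mb_{g,n}$ be the moduli stack of stable curves, with $n$ fixed and $g$ large.
We prove asymptotic formulas for its even and odd Betti numbers, uniformly in
degrees $k=o(g^{1/3})$. In this range almost all even cohomology is tautological,
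and from degree $33$ on almost all odd cohomology comes from Ramanujan's cusp form.
We then show that the $k$-th Betti number is at least $(ck)^{2k/3}$ in every
sufficiently large degree up to the middle one. As a result, from degree $Cg^{3/7}$
to the middle degree, the tautological classes together with all classes built from
curves of bounded genus span an exponentially small fraction of the cohomology.
\end{abstract}

\tableofcontents

\section{Introduction}

Let $\mathbf a_g$ and $\mathbf b_g$ denote the generating series of the
$\mathbb S_n$-equivariant motivic Euler characteristics of $\M_{g,n}$ and
$\Mb_{g,n}$. A theorem of Getzler and Kapranov \cite{GK} determines $\mathbf b_g$
from $\mathbf a_0,\dots,\mathbf a_g$, and the semi-classical expansion of Diaconu
\cite{Di} makes this explicit one genus at a time. By purity, the weight $k$ part of
$\mathbf b_g$ records the groups $H^k(\Mb_{g,n})$. The series $\mathbf a_h$, however,
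is known completely only for $h\le 2$, where it is expressed through elliptic and
Siegel modular forms. This raises two questions. How large is
\[
b_k:=\dim H^k(\Mb_{g,n},\Q)
\]
when $g$ is large? And in which degrees is most of the cohomology accounted for by
tautological classes and by input from low genus?

We study both questions for fixed $n$, allowing $k$ to grow with $g$. In small
degrees, Theorem \ref{low} gives
\begin{align}
b_{2m}&\sim \frac{(m+1)^{m+n-1}}{m!\,(m+1)!}\;g^{m},\label{even}\\
b_{2m+11}&\sim 2\binom{m+n-1}{10}\frac{(m+1)^{m+n-11}}{m!\,(m-1)!}\;g^{m-1}
\qquad(m+n\ge 11),\label{odd}
\end{align}
uniformly for $1\le m=o(g^{1/3})$. The main term of \eqref{even} counts boundary
strata. That of \eqref{odd} comes from Tate twists of the motive $\Stw$ of the cusp
form of weight $12$.

Our main result, Theorem \ref{main}, covers all large degrees. For
$k_0\le k\le 3g-3+n$ it gives
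\begin{equation}\label{bounds}
(ck)^{2k/3}\;\le \sum_{\substack{p+q=k\\ p\ne q}}h^{p,q}(\Mb_{g,n})\;\le\; b_k\;\le\;
\Big(C\max\big\{k,\sqrt{g/k}\,\big\}\Big)^{k},
\end{equation}
where $c$, $C$ and $k_0$ depend only on $n$. We deduce in Corollary \ref{transition}
that, for $Cg^{3/7}\le k\le 3g-3+n$, at most a fraction $2^{-k}$ of $H^k(\Mb_{g,n})$
is obtained by gluing tautological classes and arbitrary classes on moduli spaces of
genus at most $ck^{2/3}$. Thus the even cohomology passes from being almost entirely
tautological to being almost entirely non-tautological between the degrees $g^{1/3}$
and $g^{3/7}$. This happens far inside the stable range, in which all cohomology of
$\M_{g,n}$ is tautological.

These results fall short of a complete answer. We do not locate the transition
within the above window, and we have no asymptotic formula beyond it. The remark at
the end of the paper identifies the estimate that would have to be improved.

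Earlier work has mostly concerned a fixed degree or a fixed genus. The groups
$H^k(\Mb_{g,n})$ are known for $k=2$ and for odd $k\le 13$
\cite{AC,BFP,CLP1,CLPW}; see \cite{CLP2} and the survey \cite{Pa} for further results
in small degrees. Pikaart \cite{Pi} described the stable cohomology of $\Mb_g$, in
which the leading term of \eqref{even} for fixed $m$ is implicit, and constructed
classes of degree $33$ for large $g$. The classes counted in \eqref{odd} generalize
his. Non-tautological algebraic classes were found in \cite{GP,vZ}. Euler
characteristics of $\M_{g,n}$ in a fixed weight are studied for large $g$ in
\cite{CLPW,PW}, and Choi and Kiem \cite{CK} study the distribution of the Betti and
Hodge numbers of $\Mb_{g,n}$ as $n$ grows. The factorial growth of the total
cohomology of $\M_g$ is due to Harer and Zagier \cite{HZ}. Their formula gives no
information on the degrees in which that cohomology lies.

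The proofs use the stratification by stable graphs, as in \cite{AC,CLP2,Pi}, and two
estimates for the classes that a vertex can carry. The first is an upper bound in a
given degree, uniform in the genus. We obtain it by using Harer's arc complex
\cite{Ha1} in the whole range of its connectivity, well past the stable range. The
second is a lower bound, obtained by showing that graphs with many edges cannot
account for the Harer--Zagier Euler characteristic.

\section{Notation and preliminaries}\label{prelim}

{\bf Conventions.} Cohomology has rational coefficients. The integer $n\ge0$ is fixed
and $g\ge2$. The letters $c$ and $C$ denote positive constants depending at most on
$n$, which may change from line to line. We write $(x)_j=x(x+1)\cdots(x+j-1)$ and
$0^0=1$. The Vandermonde identity gives, for $x_1,\dots,x_r>0$,
\begin{equation}\label{vander}
\sum_{j_1+\dots+j_r=J}\ \prod_i (x_i)_{j_i}\le
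\sum_{j_1+\dots+j_r=J}\frac{J!}{j_1!\cdots j_r!}\prod_i (x_i)_{j_i}
=(x_1+\dots+x_r)_J .
\end{equation}

{\bf Stable graphs.} For a stable graph $G$, let $e(G)$ be the number of its edges,
and let $g(v)$ and $n(v)$ be the genus and the valence of a vertex $v$. Put
$\M_G=\prod_v\M_{g(v),n(v)}$, define $\Mb_G$ similarly, and let
$\xi_G:\Mb_G\to\Mb_{g,n}$ be the gluing map. The stratum attached to $G$ is
$[\M_G/\Aut(G)]$. The Euler class of its normal bundle is
\[
\epsilon_G=\prod_{\{x,x'\}}(-\psi_x-\psi_{x'}),
\]
where the product is over the edges, viewed as pairs of half-edges. The tautological
ring $RH^*(\Mb_{g,n})$ is spanned by the images under the maps $\xi_{G*}$ of
monomials in the $\psi$- and $\kappa$-classes of the vertices \cite{GP}.

{\bf Pure classes.} For a smooth Deligne--Mumford stack $X$ put $P^j(X)=W_jH^j(X)$.
This is the image of $H^j$ of any smooth compactification. Hence restriction to an
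open substack is surjective on $P^j$, and $P^*$ satisfies the K\"unneth formula.

Suppose that $X$ is also proper, and is filtered by open substacks
$\emptyset=U_{-1}\subset U_0\subset U_1\subset\cdots$ such that
$Z_e=U_e\setminus U_{e-1}$ is smooth of codimension $e$. By strictness of the weight
filtration, the Gysin sequences give exact sequences
\begin{equation}\label{gysin}
P^{k-2e}(Z_e)(-e)\longrightarrow P^k(U_e)\longrightarrow P^k(U_{e-1})\longrightarrow 0 .
\end{equation}
The same holds with coefficients in a rank one local system with monodromy $\pm1$, as
one sees on the associated double cover. For $X=\Mb_{g,n}$ we take $U_e$ to be the
locus of curves with at most $e$ nodes, and obtain the following standard fact.

\begin{lem}\label{span} --- Lift a homogeneous basis of each $P^*(\M_{h,d})$ to
$H^*(\Mb_{h,d})$. The images under the maps $\xi_{G*}$ of the tensor products of these
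lifts span $H^*(\Mb_{g,n})$. In particular,
\[
b_k\le\sum_G\dim P^{k-2e(G)}(\M_G).
\]
\end{lem}

For lower bounds we use the self-intersection formula, in the manner of \cite{Pi}.

\begin{lem}\label{indep} --- Let $\mathcal G$ be a set of pairwise non-isomorphic stable
graphs of genus $g$, with $n$ legs and $e$ edges. For $G\in\mathcal G$, let
$A_G\subset P^j(\M_G)^{\Aut(G)}$ be a Hodge substructure on which multiplication by
$\epsilon_G$ is injective. Then $\bigoplus_G A_G(-e)$ is a subquotient of
$H^{j+2e}(\Mb_{g,n})$.
\end{lem}

\begin{proof}
The strata of the graphs in $\mathcal G$ are disjoint and closed in $U_e$. The Gysin
map $\bigoplus A_G(-e)\to P^{j+2e}(U_e)$, followed by restriction to these strata, is
multiplication by the classes $\epsilon_G$. The Gysin map is therefore injective, and
its target is a quotient of $H^{j+2e}(\Mb_{g,n})$.
\end{proof}

{\bf Results used.} We rely on the following theorems.
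\begin{enumerate}
\item[(A)] If $h\ge 2j+1$, the map
$\Q[\psi_1,\dots,\psi_d,\kappa_1,\kappa_2,\dots]\to H^*(\M_{h,d})$ is an isomorphism in
degree $j$. This combines Harer stability \cite{Ha1}, in the range given in \cite{Wa},
with \cite[Proposition 2.2]{Lo} and \cite{MW}.

\item[(B)] For odd $j\le 9$, the groups $H^j(\Mb_{h,d})$ vanish \cite{AC,BFP}. The group
$H^{11}(\Mb_{h,d})$ vanishes for $h\neq 1$. For $h=1$ it is a sum of
$\binom{d-1}{10}$ copies of the two-dimensional Hodge structure $\Stw$, which has types
$(11,0)$ and $(0,11)$ \cite{CLP1}. By \eqref{gysin}, the same statements hold for
$P^j(\M_{h,d})$.

\item[(C)] As $h\to\infty$, the ordinary Euler characteristic $\chi(\M_h)$ is asymptotic
to $\zeta(1-2h)/(2-2h)$ \cite{HZ}. In particular, $|\chi(\M_h)|\ge(ch)^{2h}$ for large $h$.

\item[(D)] Let $\Gamma_{h,r}$ be the mapping class group of a surface of genus $h$ with
$r$ boundary circles, fixed pointwise. Take $h\ge1$ and $r=1$, and mark two boundary
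points. Consider the complex whose $p$-simplices are the isotopy classes of systems of
$p+1$ arcs joining these points, with disjoint interiors and connected complement. It
is $(2h-2)$-connected. The $\Gamma_{h,1}$-orbit of a simplex is determined by the
permutation comparing the orders of the arcs at the two points. The stabilizer of a
simplex fixes its vertices, and is the mapping class group of the cut surface
\cite{Ha1,Wa}.
\end{enumerate}

{\bf Ribbon graphs.} For $d\ge1$, the orbifold $\M_{h,d}\times\mathbb R_{>0}^d$ has an
$\mathbb S_d$-equivariant decomposition into quotients of open cells by finite groups
\cite{Ha2,ACG}. The cells are indexed by the connected ribbon graphs of genus $h$ with
$d$ labelled faces and all valences at least three. Such a graph has at most
$3(2h-2+d)$ edges. A \emph{root} of a ribbon graph is a distinguished half-edge. It
determines an ordering of the faces. We shall need the following elementary count.

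\begin{lem}\label{maps} --- There are at most $36^a h^{2h}$ rooted connected ribbon graphs
of genus $h$ with $a$ edges.
\end{lem}

\begin{proof}
Divide the edges into a spanning tree $T$, a set $T'$ dual to a spanning tree of the
dual graph, and $2h$ remaining edges. Walking around $T$ from the root, we meet every
edge twice. The graph is determined by the types of these $2a$ encounters, for which
there are at most $9^a$ choices, and by their pairing. The pairing for $T$ is
non-crossing, which leaves at most $4^{|T|}$ choices. There are at most $(4h)^{2h}$
pairings for the $2h$ remaining edges. These edges and $T$ form a graph with one face,
in which the edges of $T'$ are disjoint chords. This leaves at most $4^{|T'|}$ choices
for $T'$. The product of the four bounds is $36^ah^{2h}$.
\end{proof}

\section{The pure cohomology of $\M_{h,d}$}

All constants in this section are absolute.

\subsection{The upper bound}

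Let $\beta_j(h,r)$ be the supremum of $\dim H_j(\Gamma_{h,r},V)/\dim V$ over all
non-zero finite-dimensional representations $V$ over $\Q$. Replacing $V$ by its dual
shows that cohomology gives the same number.

\begin{lem}\label{cells} --- There is a constant $K$ such that
$\beta_j(h,1)\le K^hN^{j+1}$ for all $h,j\ge0$ and all $N\ge 2h+2$.
\end{lem}

\begin{proof}
We fix $N$ and use induction on $h$. The group $\Gamma_{0,1}$ is trivial, so let $h\ge1$.

The group $\Gamma_{h,1}$ is a central extension of $\pi_1(\M_{h,1})$ by $\mathbb Z$.
Hence $\beta_j(h,1)$ is at most twice the number of cells of
$\M_{h,1}\times\mathbb R_{>0}$. By Lemma \ref{maps}, this is at most $K^hh^{2h}$ when
$K$ is large. This proves the assertion for $j\ge 2h-1$.

Now let $j\le 2h-2$. By (D), the group $H_j(\Gamma_{h,1},V)$ is the equivariant homology
of the arc complex in degree $j$. The spectral sequence of the skeletal filtration
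gives
\begin{equation}\label{ss}
\beta_j(h,1)\le\sum_{p=0}^{j}\ \sum_{\sigma}\beta_{j-p}(h_\sigma,r_\sigma).
\end{equation}
Here $\sigma$ runs over the orbits of $p$-simplices, of which there are at most
$(p+1)!\le N^p$, and $(h_\sigma,r_\sigma)$ is the type of the cut surface. Each cut
raises the Euler characteristic by one and adds at most one boundary circle. Thus
\[
2h_\sigma+r_\sigma=2h-p,\qquad 1\le r_\sigma\le p+2,\qquad h_\sigma\le h-\tfrac{p+1}{2}.
\]
For $2\le r\le r_\sigma$, capping a boundary circle gives a surjection
$\Gamma_{h_\sigma,r}\to\Gamma_{h_\sigma,r-1}$. By the Birman exact sequence, its kernel is
the product of $\mathbb Z$ and a free group of rank $2h_\sigma+r-2\le N$. The $i$-th
homology of this kernel with coefficients in $V$ has dimension at most $\dim V$ times
the coefficient of $t^i$ in $(1+t)(1+Nt)$. We apply the Hochschild--Serre spectral
sequence $r_\sigma-1$ times, and then the induction hypothesis, to get
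\[
\beta_{j-p}(h_\sigma,r_\sigma)\le\big(2(1+N^{-1})\big)^{r_\sigma-1}K^{h_\sigma}N^{j-p+1}
\le 4^{p+1}K^{h-(p+1)/2}N^{j-p+1}.
\]
The right-hand side of \eqref{ss} is therefore at most
$K^hN^{j+1}\sum_{p\ge0}(4/\sqrt K)^{p+1}$. The last sum is at most $1$ for $K\ge 64$.
\end{proof}

\begin{prop}\label{upper} --- For all $j\ge 0$ and all $h,d$ with $2h-2+d>0$, we have
\[
\dim P^j(\M_{h,d})\le C^j(d+1)_j\qquad\text{and}\qquad
\dim P^j(\M_{h,d})\le C^{j+d}(h+1)^j .
\]
\end{prop}

\begin{proof}
We may assume that $j\ge1$. If $h=0$, the group vanishes, because $\M_{0,d}$ is open in
an affine space. If $h\ge 2j+1$, we use (A). The group vanishes for odd $j$, and for
$j=2s$ the number of monomials is at most $2^s\binom{d+s}{s}$. This number satisfies
both bounds.

Let $1\le h\le 2j$, and put $N=2h+2\le 6j$. The Gysin sequence of the central extension
$\Gamma_{h,1}\to\pi_1(\M_{h,1})$ and Lemma \ref{cells} give
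\[
\dim H^i(\M_{h,1},V)\le (i+1)K^hN^{i+1}\dim V
\]
for every local system $V$. If $d\ge1$, then $\M_{h,d}$ is open in the $(d-1)$-fold fiber
power of the universal curve over $\M_{h,1}$. The Poincar\'e polynomial
$(1+2ht+t^2)^{d-1}$ of the fiber is bounded coefficientwise by $(1+Nt)^{2d}$. The Leray
spectral sequence now yields
\[
\dim P^j(\M_{h,d})\le (j+1)K^hN^{j+1}\sum_{i\le j}\binom{2d}{i}
\le C^jN^j\sum_{i\le j}\binom{2d}{i}.
\]
This holds for $d=0$ as well, since $H^*(\M_h)$ injects into $H^*(\M_{h,1})$. The last
sum is at most $4^d$, which gives the second bound. It is also at most
$\binom{2d+j}{j}\le 2^j(d+1)_j/j!$. As $N^j\le(6e)^jj!$, this gives the first.
\end{proof}

\subsection{The lower bound}

\begin{prop}\label{lower} --- For every sufficiently large $h$, there exist a stable graph
$G$ of genus $h$ without legs, and integers $j_v\ge0$ indexed by its vertices, such that
\[
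e(G)\le \frac{Ch}{\log h},\qquad \sum_v j_v\le 3h,\qquad
\prod_v\dim P^{j_v}(\M_{g(v),n(v)})\ge (ch)^{2h}.
\]
\end{prop}

\begin{proof}
Deligne's weight spectral sequence for $\M_h\subset\Mb_h$ (see \cite{GK,CLPW}) gives
\[
|\chi(\M_h)|\le\sum_{G'}\dim\big(H^*(\Mb_{G'})\otimes\det E(G')\big)^{\Aut(G')}.
\]
Here $G'$ runs over the stable graphs of genus $h$, and $\det E(G')$ is the sign
character of the action on the edges. By Poincar\'e duality, at least half of each
summand lies in degrees at most $3h$.

The strata of $[\Mb_{G'}/\Aut(G')]$ are the stacks $[\M_G/\Aut(G,S)]$, where $S$ is a set
of edges of a stable graph $G$, and contracting the edges outside $S$ gives $G'$. We
apply \eqref{gysin} to these stratifications, and obtain
\begin{equation}\label{sum}
|\chi(\M_h)|\le 2\sum_{(G,S)}\dim\big(P^{\le 3h}(\M_G)\otimes\det S\big)^{\Aut(G,S)},
\end{equation}
the sum being over isomorphism classes of pairs. We shall show that the terms with many
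edges are negligible.

Fix $e\ge1$. By a \emph{decorated graph} we mean a stable graph $G$ of genus $h$ with $e$
edges, together with a cell of $\M_{g(v),n(v)}\times\mathbb R_{>0}^{n(v)}$ for each vertex
$v$. The products of these cells compute the compactly supported cohomology of
$\M_G\times\mathbb R_{>0}^{2e}$. By Poincar\'e duality, the term of \eqref{sum} indexed by
$(G,S)$ is at most the number of $\Aut(G,S)$-orbits of such products. The sum of all terms
with $e$ edges is therefore at most $2^e$ times the number of isomorphism classes of
decorated graphs.

A decorated graph is a collection of ribbon graphs, with at most $6h$ edges in all,
together with a pairing of their faces. To encode it, choose a rooted spanning tree of
$G$. Root each ribbon graph, on the face leading to its parent if it has one, and list
the ribbon graphs in depth-first order. Record which faces lead to children. These data
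determine all identifications along the spanning tree. It remains to pair $2b$ faces,
where $b$ is the first Betti number of $G$, and this can be done in at most $(2h)^b$ ways.

There are at most $C^h$ possibilities for the list of genera and numbers of edges of the
ribbon graphs, and for the marking of the faces. By Lemma \ref{maps}, the sum of the
terms of \eqref{sum} with $e$ edges is at most
\[
C^h\max_{e(G)=e}\ h^{b}\prod_v g(v)^{2g(v)}.
\]
Let $s$ be the number of vertices of $G$ with $1\le g(v)\le\sqrt h$. For these vertices
$g(v)^{2g(v)}\le h^{2g(v)-1}$. Since $\sum_v g(v)=h-b$, the expression under the maximum
is at most $h^{2h-b-s}$.

Let $V_0$ and $V_+$ be the numbers of vertices of genus zero and of positive genus. We
have $2e\ge 3V_0+V_+$ and $e=V_0+V_++b-1$. It follows that
\[
e\le 2V_++3b\le 3(b+s)+2\sqrt h .
\]
Thus the terms with $e$ edges contribute at most $C^hh^{2h-e/3}$. By (C), there is a
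constant $A$ such that the terms with $e>Ah/\log h$ contribute at most
$\frac12|\chi(\M_h)|$ to the right-hand side of \eqref{sum}.

In the remaining terms we drop the invariants and decompose $P^{\le3h}(\M_G)$ by the
K\"unneth formula. The number of triples $(G,S,(j_v))$ with $e$ edges is at most
$(Ch)^{4e+2}$. The total number with $e\le Ah/\log h$ is therefore at most $C^h$. By (C),
one of these triples contributes at least $(ch)^{2h}$.
\end{proof}

\section{Betti numbers}

\subsection{Small degrees}

\begin{thm}\label{low} --- There is a constant $c>0$ such that the following hold for
$m\ge1$ and $k\le cg^{1/3}$, with implied constants depending only on $n$.
\begin{enumerate}
\item[(i)] If $k=2m$, then both $b_k$ and $\dim RH^k(\Mb_{g,n})$ are equal to
\[
\frac{(m+1)^{m+n-1}}{m!\,(m+1)!}\,g^m\,\big(1+O(k^3/g)\big).
\]
\item[(ii)] If $k=2m+11$ and $m+n\ge11$, then
\[
b_k=2\binom{m+n-1}{10}\frac{(m+1)^{m+n-11}}{m!\,(m-1)!}\,g^{m-1}\,\big(1+O(k^3/g)\big).
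\]
The copies of $\Stw(-m)$ account for all but a fraction $O(k^3/g)$ of $H^k(\Mb_{g,n})$.
\end{enumerate}
\end{thm}

\begin{proof}
We first record two counts. Let $1\le r\le k$, and put
\[
\pi_r=\frac{g^{r-1}}{r!\,(r-1)!}.
\]
The number of weakly decreasing sequences of $r$ non-negative integers, with a given sum
at most $g$, is at most $\pi_r(1+O(k^3/g))$. Indeed, adding $(r,r-1,\dots,1)$ makes the
terms distinct and positive, and each resulting sequence yields $r!$ compositions of an
integer not exceeding $g+r^2$.

In the other direction, the number of strictly decreasing sequences of $r$ integers
$\ge5$ with sum $g$, or with sum $g-1$, is at least $\pi_r(1-O(k^3/g))$. Indeed,
subtracting $(r+4,\dots,5)$ identifies them with the partitions of an integer
$g'=g-O(r^2)$ into at most $r$ parts. There are at least $\binom{g'+r-1}{r-1}/r!$ of these.

Next, consider the trees on $a+1\ge2$ labelled vertices, carrying $n$ labelled legs. The
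Pr\"ufer code, followed by the positions of the legs, identifies them with the words of
length $a+n-1$ in the vertices. The valence of a vertex, legs included, is one more than
its number of occurrences in the word.

\emph{The lower bounds.} For (i), take the trees with $m+1$ vertices of pairwise distinct
genera $\ge5$. Put $A_G=H^0(\M_G)$, and choose any vertex as the root. For (ii), take the
trees with a root $v_0$ of genus one and $m$ other vertices of pairwise distinct genera
$\ge5$. Put $A_G=P^{11}(\M_{1,n(v_0)})\otimes1$.

These graphs have no non-trivial automorphisms. Consider the K\"unneth component of
$\epsilon_G$ that has degree zero at the root and degree two at every other vertex. Up to
sign, it is the tensor product of the $\psi$-classes at the half-edges pointing towards
the root. It is non-zero by (A), so Lemma \ref{indep} applies.

The lower bound in (i) follows. The classes obtained are those of boundary strata, and so
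are tautological. The lower bound in (ii), for the copies of $\Stw(-m)$, follows from (B).
Indeed, the sum of $\binom{n(v_0)-1}{10}$ over all words is
\begin{equation}\label{words}
\binom{m+n-1}{10}(m+1)^{m+n-11}.
\end{equation}

\emph{The upper bounds.} By Lemma \ref{span},
\begin{equation}\label{master}
b_k\le\sum_{G}\ \sum_{(j_v)}\ \prod_v\dim P^{j_v}(\M_{g(v),n(v)}).
\end{equation}
Here $G$ has $a+1$ vertices and first Betti number $b$, and $J=\sum_v j_v$ satisfies
$2a+2b+J=k$. The graph $G$ is obtained from a spanning tree by adding $b$ edges, in at
most $k^{2b}$ ways. By Proposition \ref{upper} and \eqref{vander}, the inner sum in
\eqref{master} is at most $(Ck)^J$.

Let $k=2m$, and put $t_a=(a+1)^{a+n-1}\pi_{a+1}$. Then $t_{a-1}/t_a\le k/g$ for
$1\le a\le m$. We label the vertices in order of decreasing genus. The terms of
\eqref{master} with given $(b,J)$ then contribute at most
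\[
(1+O(k^3/g))\,t_a\,k^{2b}(Ck)^J\le(1+O(k^3/g))\,t_m\,(Ck^3/g)^{b+J/2}.
\]
Summing over $b\ge0$ and even $J\ge0$ proves (i), provided $c$ is small enough.

Now let $k=2m+11$, and put $u_a=(a+1)^{a+n-1}\pi_a$. Again $u_{a-1}/u_a\le k/g$ for
$2\le a\le m$. In every non-zero term of \eqref{master}, some vertex $v_0$ carries an odd
degree $j_0$. By (B) we have $j_0\ge11$, and by (A) we have $g(v_0)\le 2J$. In particular
$a\ge1$. We label the other $a$ vertices in order of decreasing genus. By (B) and
\eqref{words}, the terms with $(b,J)=(0,11)$ contribute at most the expression in (ii).

For the other terms, write $d=n(v_0)$ and use $(d+1)_{j_0}=(d+1)_{11}(d+12)_{j_0-11}$. For
given $(G,v_0)$, Proposition \ref{upper} and \eqref{vander} bound the sum over the $(j_v)$
with $j_0\ge 11$ by
\[
C\,(d+1)_{11}\,(Ck)^{J-11}.
\]
The valence $d$ exceeds the valence of $v_0$ in the spanning tree by at most $2b$. As the
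word varies, the number of occurrences of $v_0$ has a binomial distribution with mean at
most $n+1$. The average of $(d+1)_{11}$ is therefore at most $C(b+1)^{11}$. There are at
most $2J+1$ choices for $g(v_0)$. Hence the terms with given $(b,J)$ contribute at most
\[
C(2J+1)(b+1)^{11}\,u_a\,k^{2b}(Ck)^{J-11}\le C\,u_m\,(Ck^3/g)^{b+(J-11)/2}.
\]
The sum of these bounds over $(b,J)\ne(0,11)$ is $O(u_mk^3/g)$. Since $m+n\ge11$, the main
term in (ii) is at least a positive constant times $u_m$. This proves (ii).
\end{proof}

\subsection{All degrees}

For $h\ge1$, let $H^k_{\le h}\subset H^k(\Mb_{g,n})$ be the span of the classes
$\xi_{G*}(\bigotimes_v\alpha_v)$ in which $\alpha_v$ is arbitrary when $g(v)\le h$, and
tautological when $g(v)>h$. This subspace contains $RH^k(\Mb_{g,n})$. By Lemma \ref{span}
and (A), it is the whole of $H^k(\Mb_{g,n})$ when $h\ge 2k$. Thus \eqref{bounds} is a
consequence of the following theorem.

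\begin{thm}\label{main} --- There is an integer $k_0$, depending only on $n$, such that for
$k_0\le k\le 3g-3+n$ and all $h\ge1$ we have
\begin{align}
\dim H^k_{\le h}&\le\Big(C\max\big\{h,\ \sqrt k,\ \sqrt{g/k}\,\big\}\Big)^k,\label{up}\\
\sum_{\substack{p+q=k\\p\ne q}}h^{p,q}(\Mb_{g,n})&\ge(ck)^{2k/3}.\label{down}
\end{align}
\end{thm}

\begin{proof}
We begin with \eqref{up}. Apply Lemma \ref{span} at the vertices of genus at most $h$, and
write the tautological classes at the other vertices as decorated strata. This shows that
$H^k_{\le h}$ is spanned by graphs in which every vertex carries either a monomial in $\psi$-
and $\kappa$-classes or, if $g(v)\le h$, one of the chosen lifts of pure classes.

As before, suppose that the graph has $a+1$ vertices and first Betti number $b$, and that the
vertex classes have total degree $J$, so that $2a+2b+J=k$. There are at most $4^a$ choices of
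a plane rooted spanning tree, and at most $(a+1)^n\le C^k$ choices for the legs. We now use
$k\le Cg$ and the inequality $(k/x)^x\le \exp(k)$. The numbers of choices for the genera and
for the remaining edges are at most
\[
\binom{g+a}{a}\le C^k(g/k)^a\qquad\text{and}\qquad\binom{(a+1)^2+b}{b}\le C^kk^b .
\]
There are at most $C^k$ ways of distributing the degree $J$ among the vertices. By the second
bound of Proposition \ref{upper}, there are then at most $C^kh^J$ choices for the vertex
classes. The total is at most $C^k(g/k)^ak^bh^J$. Summing over $(a,b,J)$ gives \eqref{up}.

We turn to \eqref{down}. Put
\[
\ell=\Big\lfloor \frac k3-\frac{Bk}{\log k}\Big\rfloor ,
\]
where $B$ is a large constant, to be fixed before $k_0$. Apply Proposition \ref{lower} in genus
$\ell$. Cut all edges of the resulting graph, and keep its vertices, their half-edges, and the
spaces $P^{j_v}(\M_{g(v),n(v)})$. If the graph has no edges, we give its vertex one half-edge,
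using the inclusion of $P^*(\M_\ell)$ in $P^*(\M_{\ell,1})$.

Add one or two further vertices of genus one, each with eleven half-edges and each carrying
$P^{11}(\M_{1,11})=\Stw$. Their number is chosen so that the tensor product $A$ of all these
spaces has degree $J\equiv k\pmod 2$. Call the vertices obtained so far \emph{old}, and let
$x_1,\dots,x_D$ be their half-edges. Then
\[
\dim A\ge(c\ell)^{2\ell},\qquad J\le 3\ell+22,\qquad 2\le D\le \frac{Ck}{\log k},
\]
with constants independent of $B$. The Hodge structure $A$ is a tensor product with $\Stw$. So
at least half of its dimension lies in types $(p,q)$ with $p\ne q$.

We now build a stable graph $G$. Take a path of new vertices $w_1,\dots,w_D$ of genus $17$.
Attach a loop to each $w_i$, and join $w_i$ by an edge to the half-edge $x_i$. Put the $n$ legs
on $w_1$. The resulting graph is connected, has $3D-1$ edges, and has genus at most $\ell+2+20D$.
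Since $k\le 3g-3+n$, we may choose $B$ and then $k_0$ so large that
\[
\ell+2+20D<g\qquad\text{and}\qquad k':=J+2(3D-1)\le k .
\]
Finally, increase the genus of $w_1$ until the graph has genus $g$. This is the graph $G$.

The new vertices are exactly those carrying a loop, and the two ends of the path have different
genera. An automorphism of $G$ therefore fixes every $w_i$ and every $x_i$, and can only reverse
loops. Hence $\Aut(G)$ acts trivially on $A\otimes1\subset P^J(\M_G)$.

Let $\alpha\in A$. The K\"unneth component of $(\alpha\otimes1)\epsilon_G$ having total degree $J$
at the old vertices is $\alpha\otimes f$, where $f$ is obtained from $\epsilon_G$ by setting
$\psi_{x_1}=\dots=\psi_{x_D}=0$. Every edge meets a new vertex, so $f$ is a non-zero polynomial
in the $\psi$-classes of the new vertices. At most four edges meet any $w_i$, so $f$ has degree at
most four in the classes of each $w_i$. As $g(w_i)\ge17$, it follows from (A) that $f$ is non-zero
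in cohomology.

By Lemma \ref{indep}, a Tate twist of $A$ is a subquotient of $H^{k'}(\Mb_{g,n})$. We have
$k'\equiv k\pmod 2$ and $k'\le k\le\dim\Mb_{g,n}$. By the hard Lefschetz theorem, a Tate twist of
$A$ is then a subquotient of $H^k(\Mb_{g,n})$ as well. The left-hand side of \eqref{down} is thus
at least $\frac12(c\ell)^{2\ell}$. Since $\ell=k/3-O(k/\log k)$ and $k^{k/\log k}=\exp(k)$, this is
at least $(ck)^{2k/3}$ with a smaller value of $c$.
\end{proof}

\begin{cor}\label{transition} --- There are constants $c_0,C_0>0$, depending only on $n$, such that
for $C_0\,g^{3/7}\le k\le 3g-3+n$ and $1\le h\le c_0\,k^{2/3}$ we have
\[
\dim RH^k(\Mb_{g,n})\le\dim H^k_{\le h}\le 2^{-k}\,b_k .
\]
\end{cor}

\begin{proof}
The hypothesis on $k$ gives $\sqrt{g/k}\le C_0^{-7/6}k^{2/3}$ and $\sqrt k\le C_0^{-1/6}k^{2/3}$. It
also gives $k\ge k_0$ when $C_0$ is large. For small $c_0$ and large $C_0$, the right-hand side of
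\eqref{up} is therefore at most $2^{-k}$ times that of \eqref{down}.
\end{proof}

\begin{rem}
The gap between the exponents $1/3$ and $3/7$ comes from Proposition \ref{upper}, which allows about
$j^j$ pure classes of degree $j$. The construction above produces about $j^{2j/3}$ classes of degree
$j$ on $\Mb_{g,n}$. Suppose that $\dim P^j(\M_{h,d})\le C^{j+d}j^{2j/3}$ for all $h$, $d$ and $j$. The
proof of \eqref{up} would then give
\[
b_k\le\big(C\max\{k^{2/3},\sqrt{g/k}\,\}\big)^k,
\]
so that \eqref{down} would be sharp, up to the value of $c$, for $k\ge g^{3/7}$. We expect this
stronger estimate to hold, but we have not proved it.
\end{rem}

\end{document}
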